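\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The quantum groups between $SO_N$ and $U_N^+$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all compact quantum groups $SO_N\subset G\subset U_N^+$, for $N$ odd and large enough, with no easiness assumption. They all come from $SO_N,U_N,O_N^+$ by one shift construction, which generalizes half-liberation. The parameters are circulant graphs, additive semigroups and integers. In particular, there is a continuum of non-easy quantum groups between $O_N$ and $U_N^+$.
\end{abstract}

\maketitle

\section*{Introduction}

Wang's quantum groups $O_N^+,U_N^+$ from \cite{wan} are the quantum isometry groups of the free real and complex spheres. Many other spheres lie between $S^{N-1}_\mathbb R$ and $S^{N-1}_{\mathbb C,+}$, and Banica has proposed to organize them by matching spheres, cubes and quantum groups. See \cite{ba2}, \cite{ba3}, \cite{bgo}. If such a sphere is invariant under the usual rotations, its affine quantum isometry group satisfies
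$$SO_N\subset G\subset U_N^+$$
The list of these intermediate quantum groups therefore controls the whole program, and in particular the unitary extension asked for in \cite{ba2}.

Most of the work on this list assumes that $G$ is easy in the sense of \cite{bsp}, \cite{twe}, meaning that its intertwiners are spanned by partitions. The closest results are as follows:
\begin{enumerate}
\item Mang and Weber classified in \cite{mw1}, \cite{mw2} the easy quantum groups $U_N\subset G\subset U_N^+$, in terms of cyclic groups and of additive semigroups.

\item Crossed product models were found for $O_N^*$ by Bichon and Dubois-Violette \cite{bdu}, and for unitary half-liberations by Banica and Bichon \cite{bbi}. Graph product models for the examples in (1) appear in Mang's thesis \cite{man}.

\item Without easiness, Banica, Bichon, Collins and Curran proved in \cite{bbcc} that $O_N\subset O_N^*$ is maximal, leaving open what else lies between $O_N$ and $O_N^+$.
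\end{enumerate}

We solve here the full problem, for $N$ odd and large. The answer is given by one construction. Take copies $v_j$ of the fundamental representation of $K=SO_N,U_N$ or $O_N^+$, let some pairs of copies commute, let $z$ be a unitary shifting the index $j$, and put $u=v_1z$. Our main result, Theorem 1.3, is as follows:
\begin{enumerate}
\item The quantum groups $G$ containing the scalars are such shifts. Over $SO_N$ they are indexed by all circulant graphs, finite or infinite. Over $U_N$ and $O_N^+$ they are indexed by the subsemigroups of $\mathbb N$, together with three periodic series.

\item The other quantum groups $G$ are obtained from these by setting an explicit central one-dimensional representation equal to $1$.
\end{enumerate}

The conclusion is not that everything is easy. The shifts over $SO_N$ include a continuum of non-easy quantum groups, all containing $O_N$.

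The proof has two independent parts. The first shows that $G$ has only three possible projective versions. As in Jones' work \cite{jon} we study a new invariant tensor of lowest degree, and we use the fact that it is killed by the Lie algebra $\mathfrak{so}_N$, somewhat in the spirit of \cite{ekn}. The second part determines the relations between the shifted copies of the projective version. Its starting point, that a shortest relation identifies two irreducible words, appears in the work of Izumi, Morrison and Penneys \cite{imp} on composites of two small fusion categories. See also Liu \cite{liu}.

The restrictions on $N$ are real limits of this paper. The first part needs $N$ larger than an absolute constant, which we do not compute. For $N$ even, one of the three projective versions, namely $PO_N$, is not treated.

In section 1 we construct the examples and state the theorem. Section 2 deals with projective versions, and section 3 with shortest relations. The classification is carried out in 4-5, and section 6 contains its consequences.

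\section{Shifts}

We assume $N\geq5$, and write $V=\mathbb C^N$ and $\mathbb N=\{1,2,\ldots\}$. A quantum group $G\subset U_N^+$ is identified with its Hopf $*$-algebra $\mathcal O(G)$, generated by the entries of $u$. For a word $w$ in $u,\bar u$, let $Fix_G(w)\subset V^{\otimes|w|}$ be the space of fixed vectors. The dimensions of these spaces are the \emph{moments} of $G$. We use the following standard facts \cite{ba1}, \cite{bsp}, \cite{wor}:
\begin{enumerate}
\item $G\subset H$ holds exactly when $Fix_H(w)\subset Fix_G(w)$ for all $w$. If in addition the moments agree, then $G=H$. The spaces $Fix_G(w)\cap Fix_H(w)$ are those of a quantum group $\langle G,H\rangle$.

\item The duality between $u,\bar u$ is given by $\sum_ie_i\otimes e_i$. Thus a cyclic rotation of a fixed vector is a fixed vector, and the legs of an intertwiner can be bent.

\item The fixed vectors of $O_N$ are spanned by all pairings, and those of $O_N^+$ by the noncrossing pairings. On alternating words $u\bar u\ldots u\bar u$, the noncrossing pairings are fixed by every $G$.
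\end{enumerate}

The \emph{degree} of $w$ is the number of letters $u$ minus the number of letters $\bar u$. We call $G$ \emph{graded} if it contains the scalars $\mathbb T$. The \emph{projective version} $PG$ is the quotient whose algebra is generated by the elements $u_{ij}u_{kl}^*$.

Given a graph on a set $J$, the \emph{graph product} of copies $K_j$ of a quantum group $K$ is the free product of the algebras $\mathcal O(K_j)$, divided by the commutation relations between adjacent copies. A \emph{letter of type $j$} is a nontrivial irreducible representation of $K_j$. A \emph{shuffle} of a word exchanges two consecutive letters of adjacent types, and a word is \emph{reduced} if no sequence of shuffles brings two letters of the same type together. Caspers and Fima proved in \cite{cfi} the following result:

\begin{proposition}
The irreducible representations of a graph product are the tensor products along reduced words, the empty word included. Two of them are equivalent exactly when the words differ by shuffles.
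\end{proposition}

Our examples are built from circulant graphs. We set $\mathbb Z_\infty=\mathbb Z$.

\begin{definition}
Let $K\in\{SO_N,U_N,O_N^+\}$, $d\in\mathbb N\cup\{\infty\}$ and $D=-D\subset\mathbb Z_d\setminus\{0\}$. Form the graph product of copies of $K$ over $\mathbb Z_d$, with $i,j$ adjacent when $i-j\in D$, and with fundamental representations $v_j$. In its crossed product by $\mathbb Z$, with group-like generator $z$ satisfying $zv_jz^*=v_{j+1}$, put
$$u=v_1z$$
The quantum group $K[d,D]\subset U_N^+$ generated by $u$ is called a shift over $K$.
\end{definition}

For $K=U_N$ and $d<\infty$ there is a variant, in which $v_{j+d}=v_j$ is replaced by $v_{j+d}=\bar v_j$. All the shifts are graded, and contain $SO_N$, via $v_j\to g,z\to1$.

A word in $u,\bar u$ describes a walk on $\mathbb Z$ starting at $0$. Moving the $z$ variables to the right, it becomes a word in the $v_j,\bar v_j$ times a power of $z$, with $v_j$ standing for the step $j-1\to j$, and $\bar v_j$ for the opposite step. We single out three families:
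\begin{enumerate}
\item[(I)] $SO_N[d,D]$, with $d,D$ arbitrary.

\item[(II)] $U_N\langle S\rangle$ and $O_N^+\langle S\rangle$, where $S\subset\mathbb N$ is closed under addition, and possibly empty. These are the shifts with $d=\infty$ and $D=\{\pm n|n\in\mathbb N\setminus S\}$.

\item[(III)] $U_N[d]$, $U_N[d]^-$ and $O_N^+[d]$, with $d<\infty$. Here $D=\mathbb Z_d\setminus\{0\}$, and the minus sign denotes the variant with $v_{j+d}=\bar v_j$.
\end{enumerate}

\begin{theorem}
There is $N_0$ such that, for all odd $N\geq N_0$, the quantum groups $SO_N\subset G\subset U_N^+$ are, without repetition, those in {\rm (I), (II), (III)}, and their subgroups defined by a relation $g^k=1$, with $k\in\mathbb N$, $d<\infty$, and $g$ as follows:
$$\begin{array}{c|c|c}
SO_N[d,D]&U_N[d]^-,\ O_N^+[d]&U_N[d]\\
\hline
z^d&z^{2d}&\det(v_1)\ldots\det(v_d)z^{Nd}
\end{array}$$
All of them contain $O_N$, except for the subgroups with $g^k$ of odd degree.
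\end{theorem}

For instance $U_N=U_N[1]$ and $U_N^+=O_N^+\langle\mathbb N\rangle$. Imposing $z^2=1$ on $SO_N[1,\emptyset]$, $U_N[1]^-$, $O_N^+[1]$ gives $O_N$, $O_N^*$, $O_N^+$. We first dispose of the relations $g^k=1$:

\begin{proposition}
The non-graded quantum groups $SO_N\subset G\subset U_N^+$ correspond bijectively to the pairs $(H,h)$, with $H\supset SO_N$ graded, and $h\in\mathcal O(H)$ a central group-like element of positive degree, via $\mathcal O(G)=\mathcal O(H)/(h-1)$. For $H$ in {\rm (I), (II), (III)}, these elements $h$ are the elements $g^k$ above.
\end{proposition}

\begin{proof}
Given $G$, let $H=\langle G,\mathbb T\rangle$. The two have the same fixed vectors in degree $0$. If $r$ is an irreducible representation of $H$, then $r\otimes\bar r$ has degree $0$, so $r$ remains irreducible on $G$. Thus $r$ has a $G$-fixed vector only if it is a group-like element trivial on $G$. The degree is injective on the group of such elements, so this group has a generator $h$ of positive degree. The subgroup $h=1$ contains $G$ and has the same fixed vectors, so it equals $G$. The identity matrix intertwines $huh^*$ and $u$ over $G$, and hence over $H$, so $h$ is central.

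Conversely, let $h$ be central, of degree $m>0$. It is trivial on $SO_N$. The ideal generated by $h-1$ contains no nonzero homogeneous element, so the quotient has the same fixed vectors as $H$ in degree $0$. It is also $\mathbb Z_m$-graded. Hence the above construction returns $(H,h)$.

In a shift, a group-like element of degree $m>0$ is $\gamma z^m$, with $\gamma$ a one-dimensional subrepresentation of a walk from $0$ to $m$. In (I) we have $\gamma=1$, and $z^m$ is central exactly when $d|m$. This element lies in the algebra generated by $u$ when $N$ is odd, since the alternating word $u\bar u\ldots u$ of length $N$ contains $\det(v_1)z=z$.

In the other cases we restrict $\gamma$ to the scalars in each copy of $K$. A one-dimensional representation of $O_N^+$ is trivial, and one of $U_N$ is a power of the determinant. In (II) the scalars of the first copy act by the identity character, which is impossible. In (III), let $m_j$ be the number of integers in $[1,m]$ congruent to $j$ modulo $d$. These numbers must be even for $U_N[d]^-,O_N^+[d]$, and multiples of $N$ for $U_N[d]$. They differ by at most $1$, so they are equal. This gives the elements in the table, which are central and occur in $u^{\otimes m}$.
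\end{proof}

Here, and whenever the family (I) is mentioned, $N$ is understood to be odd. In that case $O_N=SO_N\times\{\pm1\}$, which gives the last assertion of Theorem 1.3, and it remains to classify the graded quantum groups containing $O_N$.

\section{Projective versions}

We say that $G$ has \emph{type $K$} if $G$ and $K$ have the same fixed vectors on all the words $(u\bar u)^k$. The goal of this section, where $N$ has any parity, is:

\begin{theorem}
For $N$ large enough, every quantum group $O_N\subset G\subset U_N^+$ has type $O_N$, $U_N$ or $O_N^+$.
\end{theorem}

All words in this section are alternating, and may start with either letter. We assume that $G$ does not have type $O_N^+$, and let $k\geq2$ be least such that some fixed vector with $2k$ legs is not a combination of noncrossing pairings. The symbols $O,o$ refer to $N\to\infty$, and are uniform in $G$ and $k$.

Let $s_{ab}$ be the flip of the legs $a,b$, let $p_{ab}$ be the projection onto $\sum_ie_i\otimes e_i$ in these legs, and put $e_{ab}=Np_{ab}$. For distinct $a,b,c$ we have
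\begin{equation}\label{mono}
\|p_{ab}p_{ac}\|=1/N
\end{equation}
Let $f_j$ be the Jones-Wenzl projection, onto the common kernel $V_j\subset V^{\otimes j}$ of the $p_{a,a+1}$. We have $V\otimes V_j\simeq V_{j+1}\oplus V_{j-1}$, so the dimensions $d_j$ satisfy $(N-1)d_j\leq d_{j+1}\leq Nd_j$. For $j<k$ the intertwiners of $V^{\otimes j}$ are noncrossing, so $V_j$ is irreducible under $G$.

A fixed vector with $2k$ legs is called \emph{new} if it is orthogonal to the noncrossing pairings. By minimality of $k$, this is the same as being killed by all $p_{a,a+1}$, with indices modulo $2k$. The \emph{marginal} of a unit vector on some legs is the partial trace, over the other legs, of the projection onto this vector. For a fixed vector and cyclically consecutive legs, it is an intertwiner. Thus the marginal of a new unit vector on $j<k$ consecutive legs is $f_j/d_j$.

The Casimir operator of $O_N$ acts on $V^{\otimes j}$ as
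$$C=j(N-1)+2\sum_{a<b}\Omega_{ab}\quad,\quad\Omega_{ab}=-\sum_XX_aX_b=s_{ab}-e_{ab}$$
where $X$ runs over the standard basis of $\mathfrak{so}_N$, and $X_a$ is $X$ acting on the leg $a$. Let $c_j$ be the mean value of $C$ on $V_j$. The mean value of $\Omega_{12}+\ldots+\Omega_{1j}$ on $V_j$, and also that of its mirror image, is then
$$\sigma_j=(c_j-c_{j-1}-N+1)/2$$
The mean value of $C$ on $V\otimes V_j$ is $c_j+N-1$. Comparing with $V_{j+1}\oplus V_{j-1}$ gives $d_{j+1}\sigma_{j+1}=d_{j-1}(\sigma_j+N-1)$. Since $\sigma_1=0$, we obtain
\begin{equation}\label{sigma}
0<\sigma_j\leq1\qquad(j\geq2)
\end{equation}

We first show that each leg of a new vector is paired with a nearly opposite leg:

\begin{lemma}
Let $k\geq3$, let $T$ be a new unit vector, and let $a$ be a leg. Then
$$\Big\|T-\sum_{b\in B}p_{ab}T\Big\|=O(N^{-1/2})$$
where $B=\{a+k-1,a+k,a+k+1\}$. Also, $\|p_{ab}T\|=O(N^{-1/2})$ for $b\notin B\cup\{a\}$.
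\end{lemma}

\begin{proof}
We have $\sum_bX_bT=0$. Applying $-X_a$ and summing over $X$ gives
$$\sum_{b\neq a}\Omega_{ab}T=(1-N)T$$
Take the scalar product with $T$. On each side of $a$, the legs at distance at most $k-2$ contribute $\sigma_{k-1}$. By (\ref{sigma}) we get $\sum_{b\in B}\|p_{ab}T\|^2=1+O(1/N)$. Expanding the square of the norm in the statement, both assertions follow from (\ref{mono}).
\end{proof}

Next, we eliminate the two legs which are not exactly opposite:

\begin{lemma}
Let $k\geq3$, and let $P\leq f_k$ be the projection onto an irreducible representation of $G$. Then $\lambda=Tr(Pp_{1k})/Tr(P)$ is $O(N^{-1/2})$.
\end{lemma}

\begin{proof}
Let $Y$ be the projection given by $p_{1k}$ on the outer legs and $f_{k-2}$ on the inner legs. Then
$$\lambda Tr(P)=Tr(PY)\leq d_{k-2}$$
By Frobenius reciprocity $V_{k-1}\subset P\otimes V$, so $Tr(P)\geq d_{k-2}/2$. The partial traces of $P/Tr(P)$ over the first or the last leg are equal to $f_{k-1}/d_{k-1}$.

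(1) Let $k\geq5$. We regard operators as vectors, with legs $1,\ldots,k,k',\ldots,1'$ in cyclic order. By the remark on partial traces,
$$T=P-\frac{Tr(P)}{d_k}f_k$$
is new, and $\|T\|^2\leq Tr(P)$. The legs $2,2'$ are at distance $3\leq k-2$, so Lemma 2.2 gives $\|p_{22'}T\|=O(N^{-1/2})\|T\|$. On the other hand,
$$\|p_{22'}Y\|^2=\frac{d_{k-2}}{Nd_{k-3}}\|Y\|^2\geq\Big(1-\frac{1}{N}\Big)\|Y\|^2$$
Hence $Tr(TY)=O(N^{-1/2})\sqrt{Tr(P)d_{k-2}}$, and so $\lambda\leq O(N^{-1/2})+d_{k-2}/d_k$.

(2) Let $k=3,4$, and assume $\lambda\geq N^{-1/2}$. Then $Tr(P)\leq N^{k-3/2}$. The irreducible representations of $O_N$ which occur in $V^{\otimes k}$ but not in $V^{\otimes(k-2)}$ have dimension of order $N^k$. For $N$ large they therefore do not occur in $P$.

By inclusion-exclusion on the legs, the mean value of $C$ on $P$ is
\begin{equation}\label{cas}
c(P)=2c_{k-1}-c_{k-2}+2\omega=c_{k-2}+4\sigma_{k-1}+2(\omega+N-1)
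\end{equation}
where $\omega$ is the mean value of $\Omega_{1k}$. Since $\Omega_{1k}\geq1-N$, we get $c(P)>c_{k-2}$. For $k=3$ this is absurd, because $P$ is a multiple of $V$ over $O_N$.

For $k=4$, the representation $P$ is a sum of copies of the traceless symmetric square, the exterior square and the trivial representation. On these $C$ equals $2N,2N-4,0$. Thus $c(P)\leq2N$, and (\ref{cas}) gives $\lambda\geq1-O(1/N)$, so $Tr(P)\leq N^2+O(N)$. Hence $P$ has at most two nontrivial summands. Both squares must occur, since $P\otimes V\supset V_3$ contains both the traceless symmetric cube and the exterior cube. So $P$ is the sum of $V_2$ and of trivial representations, and $c(P)\leq c_2$, a contradiction.
\end{proof}

The marginal of a new unit vector on $k$ consecutive legs is a convex combination of operators $P/Tr(P)$ as above. The two lemmas therefore give, for $k\geq3$:
\begin{equation}\label{opp}
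\|T-p_{a,a+k}T\|=o(1)
\end{equation}

\begin{lemma}
For $N$ large enough we have $k\leq3$.
\end{lemma}

\begin{proof}
Assume $k\geq4$. For any fixed unit vector $Z$ and any four consecutive legs, numbered $1,\ldots,4$ for the moment, we have
\begin{equation}\label{four}
\|p_{14}f_4Z\|=o(1)
\end{equation}
Indeed, the marginal of $Z$ is an intertwiner. For $k=4$ we apply Lemma 2.3. For $k\geq5$ the space $V_4$ is irreducible, and $Tr(f_4p_{14})\leq d_2=o(d_4)$.

Regard now a new unit vector as an operator $T:V^{\otimes(k-1)}\to V^{\otimes(k+1)}$, with output legs $1,\ldots,k+1$. Then $T^*T=f_{k-1}/d_{k-1}$, so
$$Z=\sqrt{d_{k-1}}\,TT^*$$
is a fixed unit vector, with legs $1,\ldots,k+1,(k+1)',\ldots,1'$.

By (\ref{opp}) with $a=1$ we have $\|Z-p_{1,k+1}Z\|=o(1)$. Hence $\|p_{11'}Z\|=o(1)$, by (\ref{mono}). We also have $p_{12}Z=p_{1'2'}Z=0$. By Wenzl's recursion \cite{wen},
$$f_{j+1}=f_j-\frac{Nd_{j-1}}{d_j}f_jp_{j,j+1}f_j$$
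we conclude that $\|Z-f_4Z\|=o(1)$, with $f_4$ acting on the legs $2',1',1,2$.

The leg opposite to the output leg $2$ is an input leg of $T$. The operator $T'=p_{2,k+2}T$ carries this input leg identically to the output leg $2$, so $T'T'^*$ is fixed by $p_{22'}$. Moreover $T'$ is the average of the operators $gTg^{-1}$, with $g\in U_N$ acting on these two legs, so its operator norm is at most $d_{k-1}^{-1/2}$. By (\ref{opp}) we get $\|Z-\sqrt{d_{k-1}}\,T'T'^*\|=o(1)$, and so $\|Z-p_{22'}Z\|=o(1)$. This contradicts (\ref{four}), for the legs $2',1',1,2$.
\end{proof}

\begin{proof}[Proof of Theorem 2.1]
If $k=2$, all three pairings of four points are fixed. The flip then intertwines $u\bar u$ with itself, and $\bar uu$ with itself. Thus all pairings are fixed on alternating words, and the type is $O_N$.

Let $k=3$, and let $\pi$ be the pairing of opposite points. By (\ref{opp}), all new unit vectors are within $o(1)$ of the line $\mathbb C\pi$, so the new vectors form a line. The 15 pairings are asymptotically orthogonal and of equal norm. This line is therefore spanned by a vector $T$ in which $\pi$ has coefficient $1$, and the other coefficients are $o(1)$. The rotation by two legs preserves the line and $\pi$, so it fixes $T$.

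The pairings which join no two neighbors are $\pi$ and the three pairings with two crossings. The rotation by two legs permutes these three cyclically, so they have the same coefficient $\beta$. A combination of pairings killed by all $p_{a,a+1}$ is determined by these four coefficients, since it is orthogonal to the other eleven pairings. Hence the tensor $T$ is also invariant under rotation by one leg, and the six pairings with one crossing have the same coefficient $\mu$.

Regard $T$ as an operator on $V^{\otimes3}$. The algebra $End_G(V_3)$ is spanned by $f_3$ and $T$, so $T$ has at most two eigenvalues on $V_3$. On the traceless tensors it acts, up to an additive scalar, as
$$s_{13}+\beta(c+c^{-1})+\mu(s_{12}+s_{23})$$
where $c$ is a 3-cycle. On the three irreducible representations of $S_3$, which all occur, the eigenvalues of this element are
$$1+2\beta+2\mu\quad,\quad-1+2\beta-2\mu\quad,\quad-\beta\pm(1-\mu)$$
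The two which are close to $1$ must agree, and so must the two close to $-1$. This gives $\beta=\mu=0$, so $\pi$ is fixed by $G$.

Thus $ab^*c=cb^*a$ for all entries $a,b,c$ of $u$. It follows that $ab^*cd^*=cd^*ab^*$, so $PG$ is a closed subgroup of $PU_N$, containing $PO_N$. It acts irreducibly on $V_2=\mathfrak{sl}_N$, and preserves its own nonzero Lie algebra. Hence $PG=PU_N$.
\end{proof}

\section{Shortest relations}

In this section $K$ is $U_N$, $O_N^+$, or $SO_N$ with $N$ odd. The set $Irr(PK)$ is infinite, and it is generated by any of its nontrivial elements, under conjugation and taking summands of products. For $PU_N$ and $SO_N$ this holds because these groups are simple, and for $O_N^+$ it follows from the Clebsch-Gordan rules. There is a unique nontrivial element of least dimension, the \emph{basic letter}. It is $V$ for $SO_N$, and the space of traceless matrices otherwise.

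We will work in rigid $C^*$-2-categories with sums and subobjects, which are concrete in the following sense. Each 1-morphism has an underlying finite-dimensional Hilbert space, equal to $\mathbb C$ for the units. The composition, written from left to right, is the tensor product, the 2-morphisms are linear maps, and the duality is the standard one. We speak of \emph{vertices}, \emph{arrows} and \emph{intertwiners}. The representations of a quantum group $G\subset U_N^+$ give an example with one vertex.

\begin{definition}
Fix a graph product of copies of $K$. A frame is a 2-category as above in which certain letters are available at each vertex, each being realized by an irreducible arrow starting there, with the same underlying space. A path is a word of composable available letters. We require:
\begin{enumerate}
\item The available letters have dimension $>1$, and their conjugate arrows are the conjugate letters.

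\item A path of two letters of the same type decomposes as it does for $K$, into available letters and units.

\item A shuffle of a path is a path, and gives an equivalent arrow.

\item If some letter of type $j$ is available at $I$, then the letters of type $j$ from $I$ to $I$, together with the unit, form a copy $W_j$ of $Irr(PK)$, called a wall. The $K$-intertwiners between products of its elements are intertwiners.

\item The intertwiners between paths commute with the diagonal action of $SO_N\subset K$.
\end{enumerate}
\end{definition}

For a closed path $x$, let $\tau(x)$ be the multiplicity of the unit in $x$, and let $\tau_0(x)$ be the same multiplicity in the graph product.

\begin{proposition}
In any frame, one of the following holds:
\begin{enumerate}
\item $\tau=\tau_0$.

\item At some vertex, two walls of different types consist of the same arrows, up to equivalence. In particular their basic letters are equivalent.

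\item At some vertex there are walls $W,W'$, of different and non-adjacent types, such that the arrows $ab$ with $a\in W,b\in W'$ are irreducible and pairwise inequivalent, and satisfy $ab\simeq ba$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both $\tau,\tau_0$ are invariant under rotation and conjugation. A closed path which is not reduced splits into shorter closed paths, in the same way for both. Since $\tau_0$ vanishes on nonempty reduced words, we have $\tau\geq\tau_0$.

Call a closed path a \emph{relation} if $\tau>\tau_0$. Assume that relations exist, and let $L\geq2$ be their least length. A shortest relation is reduced, and so are its rotations. For paths with the same endpoints, put
$$\langle x,y\rangle=\dim Hom(x,y)=\tau(x\bar y)$$
Merging consecutive letters of the same type, and using Proposition 1.1, we get:
\begin{enumerate}
\item[(A)] $\langle x,y\rangle$ has the same value as in the graph product if $|x|+|y|<L$. This also holds if $|x|+|y|=L$ and the first letters, or the last letters, have the same type.

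\item[(B)] A reduced path $x$ is irreducible if $2|x|-2<L$.
\end{enumerate}

\emph{Step 1.} Suppose that $L=2k+1$. Cut a shortest relation into two arcs, of lengths $k$ and $k+1$. By (B) they are irreducible, so they are conjugate to each other, and have equal dimensions. This holds for every cut. Moving one letter from the longer arc to the shorter one, we see that it has dimension $1$, which is excluded.

Thus $L=2k$, and each half of a shortest relation is equivalent to the conjugate of the other half. If $k=1$ we get $s\simeq t$, for letters of different types. Then $s\bar s\simeq t\bar t$, so two walls share a nontrivial arrow, and hence coincide. This is (2). Assume from now on that $k\geq2$.

\emph{Step 2.} Let $swtw'$ be a shortest relation, with $s,t$ letters and $|w|=|w'|=k-1$. Let $W$ be the wall of $s$ at the start of $w$, and $W'$ the wall of $t$ at the end of $w$. We claim that, as sets of classes of irreducible arrows,
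\begin{equation}\label{fold}
Ww=wW'
\end{equation}

By Step 1 we have $swt\simeq\bar w'\bar tt\simeq s\bar s\bar w'$. The squared norm of $\bar w'\bar tt$ is given by closed paths of length at most $2k-1$, once $\bar tt\bar tt$ is decomposed. It can thus be computed in the graph product, and equals $\|\bar tt\|^2$. The same argument applies to $wt\bar t$, $s\bar s\bar w'$ and $\bar ssw$. As $\|\bar tt\|=\|t\bar t\|$ and $\|\bar ss\|=\|s\bar s\|$, we obtain
$$\|\bar ssw\|^2=\|wt\bar t\|^2=\|swt\|^2=\langle\bar ssw,wt\bar t\rangle$$
Hence $\bar ssw\simeq wt\bar t$.

By (A) and (B), the arrows $aw$ with $a\in W$ are irreducible and pairwise inequivalent, and so are the arrows $wb$ with $b\in W'$. Consider the set of those $a\in W$ for which $aw\simeq wb$ for some $b$. It is closed under taking summands of products. It is closed under conjugation, because $\langle\bar aw,w\bar b\rangle=\langle wb,aw\rangle$. It contains the summands of $\bar ss$, so it is the whole of $W$. By symmetry we get (\ref{fold}).

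Moreover, if $aw\simeq wb$ with $a,b$ letters, then $\bar awb\bar w$ is again a shortest relation. Indeed, $\bar awb$ has the same types as $swt$, so it is reduced, and it is orthogonal to $w$ in the graph product.

\emph{Step 3.} We show that $k=2$. Write $w=w_1\ldots w_{k-1}$ and $y=\bar w_{k-1}\ldots\bar w_2$. For any letter $b\in W'$ we have a shortest relation $\bar awb\bar w$. In it the letters $w_{k-1}$ and $\bar w_1$ are opposite, with the arc $by$ between them. Fix a letter $e$ in the wall of $w_1$ at the end of $w_1$. By Step 2 there is a letter $c_b$ such that $c_bby\simeq bye$, and
$$(ye\bar y)\,\bar b\,\bar c_b\,b$$
is a shortest relation. If $k\geq3$, then $ye\bar y$ has length $2k-3\geq k$, so the first half of this relation does not depend on $b$. The second halves are then all equivalent. But they are reduced, and end with different letters of the same type. This contradicts (A).

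\emph{Step 4.} Now $w$ is a letter. Let $W''$ be its wall at its endpoint. As $wb$ is reduced and $\bar awb\bar w$ is too, the types of $W',W''$ are different and non-adjacent. Step 2, applied to this relation, gives $W''b=bW''$ for all letters $b\in W'$. So, given a letter $e\in W''$, we have $cb\simeq be$ with $c\in W''$, and a shortest relation $be\bar b\bar c$. Step 2 applied to it gives $be\simeq eb'$ with $b'\in W'$. By (A), $cb\simeq eb'$ forces $c=e$. Thus $eb\simeq be$, and together with (A), (B) this gives (3).
\end{proof}

In the last case, the action of $SO_N$ identifies the intertwiner:

\begin{proposition}
In the situation {\rm (3)} above, let $a\in W$ and $b\in W'$ be the basic letters. Then the flip $\Sigma:a\otimes b\to b\otimes a$ is an intertwiner.
\end{proposition}

\begin{proof}
Let $c:a\otimes b\to b\otimes a$ be a unitary intertwiner. For $X\in\mathfrak{so}_N$, acting as $X_a,X_b$, put $Y=c(X_a\otimes1)c^*$. We have
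$$Y+c(1\otimes X_b)c^*=X_b\otimes1+1\otimes X_a$$
Bending the two $b$ legs of $c$ gives an intertwiner $\bar ba\to a\bar b$ between irreducible arrows, hence a multiple of a unitary. Thus $Tr(Y(X_b\otimes1))$ is a multiple of $Tr(X_a)Tr(X_b)=0$. Taking the Hilbert-Schmidt product of the above equality with $Y$, we get $\|Y\|^2=\langle1\otimes X_a,Y\rangle$. Since the two operators have the same norm, $Y=1\otimes X_a$.

It follows that $\Sigma^{-1}c$ commutes with $SO_N\times SO_N$. For $K=SO_N$ it is then a scalar. Otherwise $a,b$ split into their symmetric and antisymmetric parts $a_\pm,b_\pm$, which are irreducible and inequivalent, and $\Sigma^{-1}c$ is a phase $\chi_{\varepsilon\delta}$ on $a_\varepsilon\otimes b_\delta$.

Let $m:a\otimes a\to a$ be the traceless part of the matrix product. The intertwiner
$$c(m\otimes1)(1\otimes c^*)(c^*\otimes1):baa\to ba$$
is of the form $1\otimes m'$, because the arrows $bx$ with $x\in W$ are irreducible and pairwise inequivalent. Its component $b_\delta a_\varepsilon a_\varepsilon\to b_\delta a_\varepsilon$ is $\bar\chi_{\varepsilon\delta}$ times that of $1\otimes m$. The latter is nonzero, being given by anticommutators or commutators. So $\chi_{\varepsilon\delta}$ does not depend on $\delta$, and by symmetry it does not depend on $\varepsilon$ either.
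\end{proof}

\section{Circulant graphs}

For the type $O_N$ with $N$ odd, the shift $z$ can be found inside $\mathcal O(G)$, as a determinant. A frame with one vertex is then enough.

\begin{theorem}
For $N$ odd, the graded quantum groups $O_N\subset G\subset U_N^+$ of type $O_N$ are the shifts $SO_N[d,D]$, and these are pairwise distinct.
\end{theorem}

\begin{proof}
On the alternating word $u\bar u\ldots u$ of length $N$ all permutations are intertwiners. The top exterior power is thus a one-dimensional representation $z$, of degree $1$. The representation $v_1=uz^*$ embeds into an alternating word of length $N+1$, so its entries lie in $\mathcal O(PG)$. Restriction to $SO_N$ identifies this algebra with $\mathcal O(PO_N)=\mathcal O(SO_N)$, and $v_1$ with the fundamental representation.

Put $v_{j+1}=z^jv_1z^{-j}$ for $j\in\mathbb Z$. These representations all have the same irreducible restriction to $SO_N$, so $v_i\simeq v_j$ implies $v_i=v_j$. Let $d\in\mathbb N\cup\{\infty\}$ be the least period of the sequence $(v_j)$. Let $D\subset\mathbb Z_d\setminus\{0\}$ be the set of differences $i-j$ for which the entries of $v_i$ commute with those of $v_j$.

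The representations of $G$ form a frame for the corresponding graph product over $\mathbb Z_d$. In Proposition 3.2, the case (2) is excluded by the choice of $d$. The case (3) is excluded by Proposition 3.3 and the choice of $D$, since the flip intertwines $v_i\otimes v_j$ and $v_j\otimes v_i$ exactly when the entries commute. Hence $\tau=\tau_0$.

We have $G\subset SO_N[d,D]$ by construction, and we have just shown that the moments agree. So $G=SO_N[d,D]$. Finally, each $SO_N[d,D]$ has type $O_N$, and the above procedure recovers its parameters.
\end{proof}

\section{Semigroups and periods}

In this section $O_N\subset G\subset U_N^+$ is graded, of type $K=U_N$ or $O_N^+$, and $N\geq5$ has any parity. The elements $z,v_j$ no longer exist in $\mathcal O(G)$, and we will obtain the $v_j$ as bimodules instead.

For a finite set $I\subset\mathbb N$, let $M_I\subset End(V^{\otimes n})$ be the algebra of operators acting on the legs in $I$. Let $\mathcal I$ be the family of those $I$ for which $M_I$ is invariant under the adjoint action of $u^{\otimes n}$. This does not depend on $n\geq\max I$.

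\begin{proposition}
There is a set $S\subset\mathbb N$, closed under addition, such that $\mathcal I$ is the family of finite down-sets for the order $i\prec j\iff j-i\in S$.
\end{proposition}

\begin{proof}
The family $\mathcal I$ is closed under unions and intersections, and contains the intervals $[1,h]$. Put $I^h=[1,h]\cup(I+h)$. Conjugation by $u^{\otimes h}$ on the first $h$ legs preserves $M_{I^h}\otimes\mathcal O(G)$, so $I\in\mathcal I$ if and only if $I^h\in\mathcal I$.

Write $i\prec j$ if $i\neq j$ and every member of $\mathcal I$ containing $j$ contains $i$. This relation is transitive, and implies $i<j$. Each principal down-set is an intersection of members of $\mathcal I$, so $\mathcal I$ consists exactly of the finite down-sets. If $I$ contains $j$ but not $i<j$, the same is true of $I\cup[1,i-1]$. Hence $i\prec j$ is equivalent to $1\prec j-i+1$, and the result follows.
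\end{proof}

The algebras $M_I$ with $I\in\mathcal I$ are $C^*$-Frobenius algebras in the representation category of $G$. Their equivariant bimodules form a rigid $C^*$-2-category, see \cite{bklr}. A bimodule over two matrix algebras is determined by its multiplicity space, which we take as underlying space. The 2-category is then concrete in the sense of section 3, with vertex set $\mathcal I$.

If $I$ and $J=I\sqcup\{j\}$ are vertices, let $v_j$ be $M_J$ as an $M_I$-$M_J$-bimodule. Its underlying space is $V$. We say that $v_j$ and $\bar v_j$ \emph{cross} $j$. Thus $j$ can be crossed at $I$ when it is maximal in $I$, or minimal outside $I$. We need three observations:
\begin{enumerate}
\item[(a)] $M_{I^h}=u^{\otimes h}\otimes M_I\otimes\bar u^{\otimes h}$ is equivariantly Morita equivalent to $M_I$. So the translation $I\to I^h$ preserves all spaces of intertwiners, and a closed path through the intervals $[1,h]$ has the same fixed vectors as the corresponding word in $u,\bar u$.

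\item[(b)] If $i,j$ are incomparable, then $v_iv_j$ and $v_jv_i$ are both the bimodule $M_{I\cup\{i,j\}}$, so the flip between them is an intertwiner. By bending legs, the same holds when one or both arrows are reversed.

\item[(c)] If $1\otimes T$ or $T\otimes1$ is an intertwiner, so is $T$, by taking a partial trace. Together with (b), this shows that the intertwiners between paths of given types do not change when we move the starting vertex across some $l$ incomparable with all these types.
\end{enumerate}

\begin{proposition}
This 2-category is a frame, for the graph product over $\mathbb N$ in which two distinct types are adjacent when they are incomparable. Moreover, if $i\prec j$ can both be crossed at $I$, then the flip between the basic letters of $W_i,W_j$ at $I$ is not an intertwiner.
\end{proposition}

\begin{proof}
Any vertex at which $v_j$ starts can be joined to $\{l|l\prec j\}$ by removing, one at a time, elements incomparable with $j$. One such vertex is $[1,j-1]$. By (a) and (c), the alternating paths in $v_j,\bar v_j$ have the same intertwiners as for $K$, wherever they start. We take their nontrivial irreducible summands as the available letters of type $j$. None has dimension $1$: for $K=U_N$ they have degree $0,\pm1$, while the determinant has degree $N$. The other conditions in Definition 3.1 follow from (b) and from $O_N\subset G$.

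If $i\prec j$ can both be crossed at $I$, then $i\in I$ and $j\notin I$. Assume that the flip is an intertwiner. With $B=v_j\bar v_j$, we then have a sequence of intertwiners
$$v_iB\bar v_i\to v_i(\bar v_iv_i)B\bar v_i\to v_iB(\bar v_iv_i)\bar v_i\to v_iB\bar v_i$$
The first creates the two leftmost legs, the second is a flip, and the third contracts the two rightmost legs. Here $v_iB\bar v_i$ is $M_{I\cup\{j\}}$, as a bimodule over $M_{I\setminus\{i\}}$, and the composition is the partial trace over the leg $i$. Its range is invariant, so $(I\cup\{j\})\setminus\{i\}\in\mathcal I$. This contradicts $i\prec j$.
\end{proof}

Thus the case (3) of Proposition 3.2 does not occur. For the case (2), suppose that $i<j$ can both be crossed at $I$. We claim that whether $W_i,W_j$ coincide at $I$ depends only on $j-i$.

Indeed, they coincide exactly when the product of the two loops of length two, across $i$ and across $j$, contains the unit twice. If $i,j$ are incomparable, then by rotation and (b) this is unchanged when we move $I$ across $i$ or $j$. So we may assume $i\in I$ and $j\notin I$. Then $I$ contains the down-set $I_{ij}$ generated by $i$ and $\{l|l\prec j\}$, and its other elements are incomparable with $i$ and $j$. By (c) we may replace $I$ by $I_{ij}$, and then by $I_{ij}\cup[1,i-1]$. This is a translate of $I_{1,j-i+1}$, so the claim follows from (a). When the walls do coincide, we call $j-i$ a \emph{period} of $G$.

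\begin{theorem}
If $G$ has no period, then $G=K\langle S\rangle$. The quantum groups $K\langle S\rangle$ are pairwise distinct.
\end{theorem}

\begin{proof}
By Propositions 3.2, 3.3 and 5.2 we have $\tau=\tau_0$. By (a), this says that $G$ has the same moments as $H=K\langle S\rangle$.

For $H$ we have $u^{\otimes n}=v_1\ldots v_nz^n$, and the letters in any down-set can be shuffled to the front. So all the algebras $M_I$ with $I\in\mathcal I$ are invariant under $H$. Hence $\langle G,H\rangle$ is graded, of type $K$, and has the same family $\mathcal I$ as $G$. It has no period, because its intertwiners are intertwiners for $G$. So it also has the moments of $H$, and $G=\langle G,H\rangle=H$.

Finally, consider in $K\langle S\rangle$ the space of operators which are arbitrary on the legs $i\prec j$, traceless on the leg $j$, and trivial elsewhere. It is irreducible, since it corresponds to a reduced word. So it is the invariant subspace generated by the traceless operators on the leg $j$, and this recovers $S$.
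\end{proof}

It remains to see that a period forces the other types to commute:

\begin{theorem}
If $G$ has least period $d$, then $G$ is $U_N[d]$, $U_N[d]^-$ or $O_N^+[d]$.
\end{theorem}

\begin{proof}
(1) We claim that $S$ contains no number smaller than $d$. Otherwise, put $j=d+1$ and $l=j-\min S$, so that $1<l$ and $l\prec j$. Since $1$ and $j$ can be crossed at a common vertex, no $x$ satisfies $1\prec x\prec j$. By the choice of $l$, no $x$ satisfies $l\prec x\prec j$. Hence $1,l,j$ can all be crossed at $I_{1j}$, and $1,l$ are incomparable. By (b), the flip between the basic letters of $W_1,W_l$ is an intertwiner. The basic letters of $W_1,W_j$ being equivalent, the same holds for $W_j,W_l$. This contradicts Proposition 5.2.

(2) By (1), $v_1v_{d+1}$ is a path starting at $\emptyset$. Its endomorphism algebra has dimension $\langle\bar v_1v_1,v_{d+1}\bar v_{d+1}\rangle=2$, and is contained in $span(1,s,e)$. It is therefore spanned by $1$ and one of the projections
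$$\frac{e}{N}\quad,\quad\frac{1-s}{2}\quad,\quad\frac{1+s}{2}-\frac{e}{N}$$
Rotation exchanges $1,e$ and fixes $s$, and produces an intertwiner between the basic letters of $W_1,W_{d+1}$ at the vertex $\{1\}$. This must be a multiple of a unitary. The third projection gives $s/2-1/N$, so it is excluded.

Thus exactly one operator $t\in\{e,s\}$ is an intertwiner. The corresponding equivalence $\theta$ between the basic letters is the identity for $t=e$, and the transposition for $t=s$. In the latter case the opposite product on the basic letter is an intertwiner. This is impossible for $K=O_N^+$, where $Hom(V_2\otimes V_2,V_2)$ has dimension $1$.

(3) We claim that the moments of $G$ depend only on $K,d,t$. At the vertex $[1,h]$ the walls $W_{h+1},\ldots,W_{h+d}$ are distinct, and their types are pairwise adjacent. By Proposition 3.2, applied to these walls alone, they generate a fusion ring $R_h$ which is the $d$-th tensor power of that of $PK$.

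The ring $R_{h+1}$ is also generated by $W_{h+1},\ldots,W_{h+d}$, taken at $[1,h+1]$. Indeed, $W_{h+d+1}$ coincides there with $W_{h+1}$, by a bijection which is determined by the tensor powers of $\theta$. The arrow $v_{h+1}$ commutes with $W_{h+2},\ldots,W_{h+d}$, and multiplies with $W_{h+1}$ as in $K$. Hence
$$x\to v_{h+1}x\bar v_{h+1}\quad,\quad x\to\bar v_{h+1}xv_{h+1}$$
are maps $R_{h+1}\to R_h$ and $R_h\to R_{h+1}$, determined by $K,d,t$. Any word of degree $0$, started at a large enough height $h$, is obtained from the empty word by products and by these two operations. This proves the claim.

(4) The assumptions used in (3) are equivalent to the following ones: $G$ is graded of type $K$, all subsets of $[1,d]$ belong to $\mathcal I$, the operator $t_{1,d+1}$ intertwines $u^{\otimes(d+1)}$, and $u^{\otimes d}$ is irreducible. This follows from (b) and (c), together with the description of $R_h$, which shows that $u^{\otimes d}$ is irreducible when there is no period smaller than $d$.

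Let $H$ be $U_N[d]$, $U_N[d]^-$ or $O_N^+[d]$, according as $(K,t)$ is $(U_N,s)$, $(U_N,e)$ or $(O_N^+,e)$. Then $H$ satisfies the above conditions. So does $\langle G,H\rangle$, since the irreducibility passes to larger quantum groups, and the other conditions are preserved by intersecting fixed spaces. By (3) the three quantum groups have the same moments, and so $G=\langle G,H\rangle=H$.
\end{proof}

\section{Consequences}

\begin{proof}[Proof of Theorem 1.3]
By Proposition 1.4 we may assume that $G$ is graded, so that it contains $O_N$. By Theorem 2.1 it has one of three types, and by Theorems 4.1, 5.3 and 5.4 it belongs to (I), (II) or (III).

The type determines $K$, and we have seen that there are no repetitions inside (I) or (II). In (II) all the representations $u^{\otimes n}$ are irreducible. In (III) the first reducible one is $u^{\otimes(d+1)}$, and its intertwiners determine $t$. So there are no repetitions at all.
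\end{proof}

In particular, for $N$ as in Theorem 1.3, the affine quantum isometry group of any rotation invariant, non-degenerate algebraic submanifold of $S^{N-1}_{\mathbb C,+}$ is in our list. The condition $u=\bar u$ forces $d=1$ and $z^2=1$, and leaves only $SO_N,O_N,O_N^*,O_N^+$.

The unitary picture is very different, and cannot be seen from partitions:

\begin{theorem}
Let $N\geq5$ be odd, and let $D=-D\subset\mathbb Z\setminus\{0,\pm1\}$ be nonempty. Then $SO_N[\infty,D]$ is not easy. Thus there is a continuum of non-easy quantum groups $O_N\subset G\subset U_N^+$.
\end{theorem}

\begin{proof}
A partition fixed by $O_N$ is a pairing. By Theorem 4.1, it is enough to show that any pairing $\pi$ fixed by $SO_N[\infty,D]$ is also fixed by $SO_N[\infty,\emptyset]$. The legs of $\pi$ are the steps of a closed walk on $\mathbb Z$, and each has a type $j$.

Map $v_j$ to $diag(g_j,g_j,1,\ldots,1)$, where the $g_j$ are the generators of the graph product of copies of $\mathbb Z_2$. Consider the basis tensor with index $1$ on a chosen string of $\pi$, and index $3$ elsewhere. It occurs in $\pi$, so its weight is trivial, and the string joins legs of the same type. Using index $1$ on two crossing strings of types $i\neq j$, we get $g_ig_jg_ig_j=1$, and so $i-j\in D$.

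Suppose that strings of types $i<j$ cross, with $j-i$ minimal. Then $j-i\geq2$, and we choose $l$ with $i<l<j$. The two strings cut the boundary into four arcs, each containing an odd number of legs of type $l$. Some string of type $l$ therefore joins two different arcs, and crosses one of the two given strings. This contradicts minimality.

So only strings of the same type cross. Then $\pi$ is obtained by nesting and concatenating pairings of a single type, and it is fixed by the free product.
\end{proof}

Two cases remain open here. For small odd $N\geq5$, sections 3-5 apply, and only Theorem 2.1 is missing. For $N$ even and large, the graded quantum groups of type $U_N$ or $O_N^+$ are again those in (II), (III). For the type $O_N$, however, each wall contains a one-dimensional representation of order two, the determinant, and Proposition 3.2 does not apply. These determinants generate reflection groups, so we expect the noncommutative cubes of \cite{ba2} to enter that classification as further parameters.

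\end{document}
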